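# An Ax–Schanuel theorem for the Painlevé transcendents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the algebraic relations among the transcendents of the six Painlevé equations, for all parameter values outside the Picard case. Every relation comes from the classical Bäcklund and folding transformations. More generally, we prove an Ax–Schanuel inequality for Painlevé transcendents evaluated at arbitrary holomorphic arguments. We also show that the Galois groupoid of every such equation is as large as possible.

## 1. Introduction

The Painlevé equations are

$$
\begin{aligned}
P_{I}:\ & y''=6y^2+t,\qquad\qquad P_{II}:\ y''=2y^3+ty+\alpha,\\
P_{III}:\ & y''=\tfrac{y'^2}{y}-\tfrac{y'}{t}+\tfrac{\alpha y^2+\beta}{t}+\gamma y^3+\tfrac{\delta}{y},\\
P_{IV}:\ & y''=\tfrac{y'^2}{2y}+\tfrac32y^3+4ty^2+2(t^2-\alpha)y+\tfrac{\beta}{y},\\
P_{V}:\ & y''=\big(\tfrac1{2y}+\tfrac1{y-1}\big)y'^2-\tfrac{y'}t+\tfrac{(y-1)^2}{t^2}\big(\alpha y+\tfrac\beta y\big)+\tfrac{\gamma y}t+\tfrac{\delta y(y+1)}{y-1},\\
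P_{VI}:\ & y''=\tfrac12\big(\tfrac1y+\tfrac1{y-1}+\tfrac1{y-t}\big)y'^2-\big(\tfrac1t+\tfrac1{t-1}+\tfrac1{y-t}\big)y'\\
&\qquad+\tfrac{y(y-1)(y-t)}{t^2(t-1)^2}\big(\alpha+\tfrac{\beta t}{y^2}+\tfrac{\gamma(t-1)}{(y-1)^2}+\tfrac{\delta t(t-1)}{(y-t)^2}\big).
\end{aligned}
$$

A *transcendent* is a local holomorphic solution $y$ such that $t,y,y'$ are algebraically independent over $\mathbb C$. We discard $P_{III}$ with $\alpha=\gamma=0$ or $\beta=\delta=0$, and $P_V$ with $\gamma=\delta=0$. These have rational first integrals, and so have no transcendents.

### Known results

Nishioka [Ni] proved that distinct solutions of $P_I$ and their derivatives are algebraically independent over $\mathbb C(t)$. Nagloo and Pillay [NP] and Nagloo [N3] proved the same for each equation whose parameters are algebraically independent over $\mathbb Q$. Relations between different equations with generic parameters were treated in [N2, FN]. Eagles and Nagloo [EN], building on [N1], recently classified the relations within the family $P_{II}$ for all $\alpha$.

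Freitag and Nagloo [FN] ask for the classification across all families and all parameters. To our knowledge even geometric triviality was open for arbitrary parameters in $P_{III}$–$P_{VI}$. The results above also all concern functions of the same variable $t$.

Malgrange conjectured that the Galois groupoids of the Painlevé equations are maximal. This is known for $P_I$ [Ca], for $P_{II}(0)$ [CW], for $P_{VI}$ outside the Picard case [CL], and for very general parameters in each family [CD].

### Classical transformations

By a *Bäcklund transformation* we mean a composite of the following maps and their inverses (see [GLS, KNY, Sa]):

- the extended affine Weyl group symmetries;
- the scalings $(t,y)\mapsto(\lambda t,\mu y)$, and $y\mapsto 1/y$ for $P_{III}$;
- Gromak's equivalence between $P_V$ with $\delta=0$ and $P_{III}$.

Each changes $t$ algebraically and is birational over $\mathbb C(t)^{alg}$.

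There are also *foldings* [TOS]. The six below send a solution $z(s)$ of the source to a solution $y(t)$ of the target. They are rational over $\mathbb C(t)^{alg}$, of degree 2, except that F2 has degree 3. For $P_{VI}$ we write $(2\alpha,-2\beta,2\gamma,1-2\delta)=(\theta_1^2,\dots,\theta_4^2)$.

| | source | target | formula |
|---|---|---|---|
| F1 | $P_{II}(0)$ | $P_{II}(\frac12)$ | $y=2^{-1/3}z'/z,\ t=-2^{1/3}s$ |
| F2 | $P_{IV}(0,-\frac29)$ | $P_{IV}(1,0)$ | see [TOS]; $t/s$ is constant |
| F3 | $P_{III}(0,0,a,b)$ | $P_{III}(\frac a2,\frac b2,0,0)$ | $y=z^2,\ t=s^2$ |
| F4 | $P_V(a,-a,0,b)$ | $P_V(4a,0,\frac b4,0)$ | $y=(z+1)^2/4z,\ t=s^2$ |
| F5 | $P_{III}(a,-a,b,-b)$ | $P_V(0,0,-4a,-8b)$ | $y=(z+1)^2/(z-1)^2,\ t=s$ |
| F6 | $P_{VI}$, $\theta=(a,a,b,b)$ | $P_{VI}$, $\theta=(2a,2b,0,0)$ | Landen's transformation [Ma] |

Two pairs $(t_1,y_1)$ and $(t_2,y_2)$ are *classically related* if locally they are joined by a finite chain of Bäcklund transformations, foldings and inverses of foldings.

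An equation is of *Picard type* if it is Bäcklund equivalent to $P_{VI}(0,0,0,\frac12)$. Its solutions satisfy further relations coming from the addition law of an elliptic curve, so it must be excluded.

### New results

**Theorem A (Ax–Schanuel).** *Let $y_1,\dots,y_n$ be transcendents of any Painlevé equations not of Picard type. Let $t_1,\dots,t_n$ be nonconstant holomorphic functions on a domain $U\subset\mathbb C^\ell$, with $t_i(U)$ in the domain of $y_i$. If no two of the pairs $(t_i,y_i(t_i))$ are classically related, then*

$$\operatorname{trdeg}_{\mathbb C}\mathbb C\big(t_i,\,y_i(t_i),\,y_i'(t_i):1\le i\le n\big)\ \ge\ 2n+\operatorname{rank}(\partial_jt_i).$$

For example, a classical change of variable either has the form $t\mapsto\lambda t^r$ or preserves $\{0,1,\infty\}$. So for distinct constants $c_i$, the functions $y_i(t+c_i)$ and $y_i'(t+c_i)$ are always algebraically independent over $\mathbb C(t)$.

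**Theorem B (all algebraic relations).** *Let $y_1,\dots,y_n$ be transcendents on a common disc, of equations not of Picard type.*

1. *The functions $y_1,y_1',\dots,y_n,y_n'$ are algebraically independent over $\mathbb C(t)$ if and only if no two of the pairs $(t,y_i)$ are classically related.*
2. *Suppose the $y_i$ solve the same equation. The group $A$ of its Bäcklund self-transformations fixing $t$ has order at most $4$. Independence holds if and only if the $y_i$ lie in distinct $A$-orbits.*

This answers the question of [FN]. Foldings must be allowed, as F5 shows. By Seidenberg's embedding theorem, the transcendents of every non-Picard equation form a geometrically trivial, $\omega$-categorical set in a differentially closed field. This set is strictly disintegrated exactly when $A=1$.

In Hamiltonian coordinates a Painlevé equation reads $\Phi'=V(t,\Phi)$, with $V$ rational and divergence-free. Given a transcendent, let $\Phi(t;\varepsilon)$ be the solution obtained by adding $\varepsilon\in\mathbb C^2$ to its value at a general point $t_0$. Then $\det(\partial\Phi/\partial\varepsilon)=1$. Let $K^{(m)}$ be the field generated over $\mathbb C(t)$ by the Taylor coefficients of $\Phi$ at $\varepsilon=0$ of order at most $m$.

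**Theorem C (Galois groupoid).** *For every transcendent of a non-Picard equation and every $m$, the transcendence degree of $K^{(m)}$ over $\mathbb C(t)$ is $(m+1)(m+4)/2$.*

This is the largest value compatible with $\det(\partial\Phi/\partial\varepsilon)=1$. Thus the Galois groupoid of the foliation is the full groupoid preserving the transverse area form, for all non-Picard parameters.

**Method.** A relation between two transcendents is unramified over Okamoto's space of initial conditions with its Riccati curves removed. We compute the fundamental group of this surface (§3) and deduce that the relation is classical (§4). This gives a geometric form to Nishioka's use of invariant divisors. In §5 we exclude invariant line fields and affine structures, the two obstructions also considered in [Ca, CL]. In §6 we adapt the method of [Ax, BCFN] to an infinite-dimensional simple Lie algebra, and so reduce Theorem A to pairs.

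## 2. Okamoto spaces

Up to Bäcklund transformations there are eight types of equation. We normalise the scaling parameters as in [KNY, Sa]. Root lattices are taken negative definite, and $R^\perp$ is the orthogonal complement of $R$ in $E_8$.

| equation | $R$ | $R^\perp$ |
|---|---|---|
| $P_I$ | $E_8$ | $0$ |
| $P_{II}$ | $E_7$ | $A_1$ |
| $P_{III}$, $\gamma\delta\ne0$ | $D_6$ | $2A_1$ |
| $P_{III}$, $\gamma=0$, $\alpha\delta\ne0$ | $D_7$ | $\langle-4\rangle$ |
| $P_{III}$, $\gamma=\delta=0$, $\alpha\beta\ne0$ | $D_8$ | $0$ |
| $P_{IV}$ | $E_6$ | $A_2$ |
| $P_V$, $\delta\ne0$ | $D_5$ | $A_3$ |
| $P_{VI}$ | $D_4$ | $D_4$ |

Let $B$ be $\mathbb C$ for I, II, IV, $\mathbb C^*$ for III, V, and $\mathbb C\setminus\{0,1\}$ for VI. We use the following standard facts [Ok, Sa, STT, KNY].

**(G1) Surfaces.** There is a smooth projective family $S\to B$ of rational surfaces of Picard rank 10, with function field $\mathbb C(t,y,y')$. It carries a relative 2-form $\omega$ with divisor $-Y$, where $Y=\sum m_iD_i$ and $Y\cdot D_i=0$. On each fibre, $D=\sum D_i$ is a normal crossing divisor of $(-2)$-curves whose graph is the affine Dynkin diagram of $R$.

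The function $y$ is a morphism $S_t\to\mathbb P^1$ with connected fibres. The fibres containing components of $D$ lie over $\infty$ (I, II), over $0,\infty$ (III, IV), over $0,1,\infty$ (V), and over $0,1,t,\infty$ (VI).

**(G2) Flow.** The equation defines a regular vector field $v$ on $X=S\setminus D$ that lifts $\partial_t$ and preserves $\omega$. Its flow along any path in $B$ is a biholomorphism between fibres of $X$. The field $v$ is a section of $T_S(-\log D)\otimes\mathcal O(D)$ and has a pole along $D$. (The pole bound is [STT, Theorem 6.1]. It persists under specialisation of parameters.)

**(G3) Periods.** Let $Q\subset\operatorname{Pic}S_t$ be the orthogonal complement of the $D_i$. It equals $H_2(X_t,\mathbb Z)$ and is negative semidefinite with radical $\mathbb ZY$. Integration of $\omega$ gives $\chi:Q\to\mathbb C$ with $\chi(Y)\ne0$. We normalise $\chi(Y)=1$. The $(-2)$-classes in $Q$, if any, form an affine root system. The values of $\chi$ on a basis of $Q$ give the parameters of the equation.

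**(G4) Symmetries.** The isometries of $\operatorname{Pic}S_t$ that permute the $D_i$ form a group $W\rtimes\Pi$. Here $W$ is the Weyl group and $\Pi$ is the subgroup permuting the simple roots. This group acts by Bäcklund transformations, with the natural action on $\chi$.

Order $\mathbb C$ lexicographically, and call $\chi$ *dominant* if it is nonnegative on the simple roots. Every $W$-orbit contains a dominant $\chi$. For dominant $\chi$, the complete curves in $X_t$ represent exactly the simple roots on which $\chi$ vanishes. Moreover each $\pi\in\Pi$ then acts by isomorphisms of surfaces inducing $\pi$ on Picard groups.

Let $C_j$ be the complete irreducible curves in $X_t$. Their classes lie in $\ker\chi$, which is negative definite. So they are finitely many $(-2)$-curves, spanning a root lattice $\Lambda$. They are the *Riccati curves* of [ST], and they sweep out a closed algebraic subset invariant under the flow. Let $X^\circ\subset X$ be its complement, and put

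$$M=X_t^\circ=S_t\setminus\Big(D\cup\bigcup C_j\Big).$$

By (G4), $\Lambda=4A_1$ exactly in the Picard case.

**Lemma 2.1.** *Regular functions on $M$ are constant, and $[\omega]\neq0$ in $H^2(M,\mathbb C)$.*

*Proof.* The polar divisor of a nonconstant regular function is nef and supported on $D\cup\bigcup C_j$. Hence it equals $mY$ with $m>0$. The zero divisor is then a complete curve in $X_t$ of class $mY$, contradicting $\chi(Y)\neq0$.

The class $Y$ is orthogonal to all $D_i$ and $C_j$, so it is represented by a 2-cycle in $M$. The integral of $\omega$ over this cycle is 1. ∎

The next lemma is a form of the classical irreducibility theorems. We include a uniform proof.

**Lemma 2.2.** *$X^\circ$ contains no $v$-invariant algebraic surface.*

*Proof.* Fix a general $t$. Since $v(t)=1$, the polar part of $v$ is a nonzero section of $T_{S_t}(-\log D)(D)|_D$. The bundle $\mathcal O(Y)|_D$ is trivial, because $D$ is a tree of rational curves on which $Y$ has degree zero. Contraction with $\omega$ therefore turns the polar part into a nonzero section $\eta$ of $\Omega^1_{S_t}(\log D)|_D$.

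The residue of $\eta$ along $D_i$ is a constant $c_i$. Let $f$ be a rational function vanishing simply along $D_i$. The residue theorem for $\eta-c_i\,df/f$ on $D_i$ gives $\sum_jc_jD_j\cdot D_i=0$. Hence $c_i=cm_i$ for one constant $c$. If $c=0$, then $\eta$ is a holomorphic 1-form on each $D_i\cong\mathbb P^1$, and so vanishes. Thus $c\ne0$.

Let $w$ be the product of $v$ with a local equation of $D$. Along $D$, the field $w$ is tangent to the fibres of $S\to B$. By the above it does not vanish at smooth points of $D$. At a node, where $D_i=\{x_1=0\}$ and $D_j=\{x_2=0\}$, we have

$$w=x_1x_2\,\partial_t+a_1x_1\partial_{x_1}+a_2x_2\partial_{x_2},\tag{1}$$

with $a_1,a_2$ nonzero and $a_1/a_2=-m_j/m_i$ at the node.

Let $Z$ be the closure in $S$ of an irreducible invariant surface in $X^\circ$. Its general fibre is not made of Riccati curves, so $Z\cap D$ contains a curve $\Gamma$ dominating $B$. The field $w$ is tangent to $\Gamma$ and vertical there, so it vanishes on $\Gamma$. Thus $\Gamma$ consists of nodes.

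Parametrise a branch of $Z$ at a general point of $\Gamma$ by $(s,t)$, with $x_1=s^k$ and $x_2=s^l\cdot(\text{unit})$, where $k,l>0$. Computing $w(x_1)/x_1$ and $w(x_2)/x_2$ at $s=0$ gives $a_1/a_2=k/l>0$. This contradicts (1). ∎

## 3. The fundamental group

**Proposition 3.1.** *For a non-Picard equation, $\pi_1(M)$ is finite. If it is nontrivial, the equation is Bäcklund equivalent to the target of one of F1–F6.*

*Proof.* We have $Y^\perp/\mathbb ZY=E_8$. In this lattice the $D_i$ span $R$, and $Q/\mathbb ZY=R^\perp$ contains $\Lambda$.

*Step 1: there is a $(-1)$-curve disjoint from the $C_j$.* Every root sublattice of a lattice $R^\perp$ in the table is primitive, except $4A_1\subset D_4$. Hence $\mathbb ZY\oplus\Lambda$ is primitive in the unimodular lattice $\operatorname{Pic}S_t$. So there is a class $e$ with $e\cdot Y=1$ and $e\cdot C_j=0$ for all $j$.

The reflections in the $D_i$ generate an affine Weyl group fixing $Y$ and the $C_j$. Since $e\cdot Y>0$, we can use it to arrange that $e\cdot D_i\ge0$ for all $i$. The number $e^2$ is odd, so after adding a multiple of $Y$ we have $e^2=-1$.

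By Riemann–Roch, $e$ is effective. Write $e=E+Z$, where $E$ is irreducible with $E\cdot Y=1$, and $Z\geq0$ is supported on the $D_i$ and $C_j$. Adjunction gives

$$-1\le E^2=-1-2\,e\cdot Z+Z^2\le-1.$$

Thus $Z^2=e\cdot Z=0$, which forces $Z=0$. So $E$ is the required curve. It meets $D$ once, transversally, on a component $D_0$ of multiplicity one.

*Step 2: $\pi_1(M)$ is abelian.* The divisor $Y+E$ is nef with square 1. Contracting $E$ therefore gives a weak del Pezzo surface of degree 1. Its anticanonical pencil contains the image of $Y$. The pencil has a single base point, which lies on the image of $D_0$, and its general member is smooth of genus one.

The pencil defines a morphism $M\setminus E\to\mathbb A^1$ whose general fibre is a once-punctured torus. Every fibre has a reduced component, namely the one whose closure contains the base point. By [No, Lemma 1.5], for such a morphism the sequence $\pi_1(\text{fibre})\to\pi_1(M\setminus E)\to\pi_1(\mathbb A^1)$ is exact.

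Hence $\pi_1(M)$ is generated by two elements whose commutator is a meridian of $D_0$. This meridian is trivial, because $E\cap M\cong\mathbb C$ contains one.

*Step 3: homology.* The group $H_1(M,\mathbb Z)$ is the cokernel of the map sending a class in $\operatorname{Pic}S_t$ to its intersection numbers with the $D_i$ and $C_j$. These curves are linearly independent. So $H_1(M,\mathbb Z)$ is finite, and dual to the torsion of $E_8/(R\oplus\Lambda)$.

For $R=D_8$ this torsion has order 2. Otherwise $R$ is primitive, and the torsion is $\big((R^\perp)^*\cap\mathbb Q\Lambda\big)/\Lambda$. This vanishes if $\Lambda=0$, for $A_1\subset A_2$, and for $A_1$ or $A_2$ inside $A_3$ or $D_4$. The remaining cases are as follows, with dominant parameters taken up to $\Pi$.

| $R$ | condition | parameters | folding |
|---|---|---|---|
| $E_7$ | $\Lambda=A_1$ | $\alpha=\frac12$ | F1 |
| $E_6$ | $\Lambda=A_2$ | $(\alpha,\beta)=(1,0)$ | F2 |
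| $D_8$ | none | all | F3 |
| $D_6$ | $\Lambda\ne0$ | $\beta=0$ in the form $P_V(\alpha,\beta,\gamma,0)$ | F4 |
| $D_5$ | two disjoint Riccati curves | $\alpha=\beta=0$ | F5 |
| $D_4$ | two disjoint Riccati curves | two of the $\theta_i$ vanish | F6 |

This proves the proposition. ∎

## 4. Relations between two transcendents

In the notation of Theorem A, put $K_i=\mathbb C(t_i,y_i(t_i),y_i'(t_i))\cong\mathbb C(X_i)$. Throughout this section assume $K_1^{alg}=K_2^{alg}$. Then $t_2$ is locally a function of $t_1$, so $v_1$ and $v_2$ define the same foliation on any variety with function field $K_1K_2$.

**Lemma 4.1.** *$t_2$ is algebraic over $\mathbb C(t_1)$.*

*Proof.* Suppose not. Let $c\in\mathbb P^1\setminus B_2$, and put $\tau=t_2-c$, or $\tau=1/t_2$ if $c=\infty$. Let $N$ be the normalisation of $X_1^\circ$ in $K_1K_2$.

If $1/\tau$ were regular on $N$, its minimal polynomial over $K_1$ would have coefficients regular on $X_1^\circ$. These lie in $\mathbb C(t_1)$ by Lemma 2.1, contrary to our assumption. So $\tau$ vanishes along a prime divisor $Z\subset N$.

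By Lemma 2.2, the image of $Z$ is generically transverse to $v_1$. Near a general point of $Z$ we can therefore choose coordinates $(s,z_1,z_2)$ such that the leaves are $z=\text{const}$ and $\tau=s^m$. Near this point $y_2$ is meromorphic, and off $Z$ the map to $X_2$ is a local biholomorphism.

Consequently there is a nonempty open subset $O$ of a fibre $X_{2,b}$, with $b$ near $c$, having the following property. The solutions with initial value in $O$ are single-valued in $s$, and their $y$-coordinate is meromorphic on $\{|s|<\epsilon\}\times O$.

The $m$-th power of the monodromy around $c$ is the identity on $O$, hence on all of $X_{2,b}$. So the $y$-coordinate of the flow is meromorphic on $\{0<|s|<\epsilon\}\times X_{2,b}$. By Levi's theorem (meromorphic functions extend from Hartogs figures), it extends across $s=0$. Thus *every* solution of the second equation is meromorphic in $\tau^{1/m}$ at $c$. This holds for each $c$, with $m$ depending on $c$.

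If $B_2$ is $\mathbb C$ or $\mathbb C^*$, it follows that $y_2$ is algebraic, a contradiction.

For $P_{VI}$ put $x_1=y$, $x_2=t/y$ and $\lambda=ty'/y$. With a dot denoting $t\,d/dt$, the equation becomes

$$\dot x_1=\lambda x_1,\qquad \dot x_2=(1-\lambda)x_2,\qquad\dot\lambda=O(|x_1|+|x_2|),$$

with right-hand side holomorphic near $x_1=x_2=0$. Start with $\lambda=\frac12+i$ and $x_1,x_2$ small and nonzero. As $t\to0$ along a ray, $x_1$ and $x_2$ decay exponentially in $|\log t|$, and $\lambda$ stays near $\frac12+i$. But for a Puiseux series, $ty'/y$ tends to a rational number. This is again a contradiction. ∎

Put $k=\mathbb C(t_1)^{alg}=\mathbb C(t_2)^{alg}$ and $d_i=[kK_1K_2:kK_i]$.

**Lemma 4.2.** *On general fibres, after finite sets are removed, the correspondence is a connected finite étale cover of $M_1$ of degree $d_1$ and of $M_2$ of degree $d_2$. In particular $\pi_1(M_1)$ and $\pi_1(M_2)$ have isomorphic subgroups of indices $d_1$ and $d_2$.*

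*Proof.* Let $T$ be a curve, étale over $B_1$ and $B_2$, with function field $k\cap K_1K_2$. Pull both families back to $T$. Let $N$ now be the normalisation of the Zariski closure of our pair of solutions in $X_1\times_TX_2$. Its general fibre over $T$ is irreducible. Let $\rho_i:N\to X_i$ be the projections.

By (G2), the flows trivialise $X_1$, $X_2$, $N$ and the $\rho_i$ analytically over small discs in $T$. Let $O_i\subset X_i^\circ$ be the largest Zariski open set over which $\rho_i$ is finite étale. It consists of the points over a neighbourhood of which $\rho_i$ is a proper local biholomorphism. So it is invariant under the flow. By Lemma 2.2 its complement in $X_i^\circ$ has finite fibres over $T$.

Put $N_i=\rho_i^{-1}(O_i)$. The set $\rho_1(N_1\setminus N_2)$ is a proper closed invariant subset of $O_1$, so it too has finite fibres. The same holds with the indices exchanged. Thus the fibres of $N_1$ and $N_2$ differ by finite sets. Removing a finite set from a smooth surface does not change its fundamental group. ∎

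**Lemma 4.3.** *If $d_1=d_2=1$, the correspondence is an isomorphism on general fibres of $S_1$ and $S_2$, and it is a Bäcklund transformation.*

*Proof.* Let $\phi$ be the birational map between general fibres. By Lemma 4.2, every curve contracted by $\phi$ or $\phi^{-1}$ lies outside $M_1$ or $M_2$, and so is a $(-2)$-curve.

Suppose $\phi$ is not a morphism, and resolve it minimally. The last exceptional curve has square $-1$. It maps onto a curve of square at least $-1$ that is contracted by $\phi^{-1}$, which is impossible. By symmetry $\phi$ is an isomorphism.

The divisor $D$ is the only connected component of the complement of $M$ that is not negative definite. So $\phi$ preserves $D$ and $Y$, and the equations have the same type. Also $\phi^*\omega_2$ is a constant multiple of $\omega_1$. The constant is 1 because $\chi(Y)=1$, so $\phi$ preserves $\chi$.

After Bäcklund transformations we may assume both parameters are dominant. A root is then positive exactly when $\chi$ is positive on it or it is a sum of Riccati curves. Hence $\phi$ preserves the positive roots, and $\phi_*\in\Pi$. By (G4) we may compose with a Bäcklund transformation and assume that $\phi_*$ is the identity. The two equations are now the same.

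The map $\phi$ preserves the pencil of level curves of $y$, and it fixes each $D_i$. By (G1),

$$y_1=c\,y_2+d,\qquad t_2=\varphi(t_1),\qquad c,d,\varphi\in k.$$

Here $d=0$ for III–VI, $c=1$ for V and VI, and $\varphi=t$ for VI. In the cases other than VI, substitute into the equation and compare coefficients.

- For I, II, IV, the term linear in $y'$ shows that $c^2\varphi'$ (I, II) or $c\varphi'$ (IV) is constant. The top power of $y$ gives $\varphi'^2=c$ (I) or $\varphi'^2=c^2$ (II, IV). So $c$ and $\varphi'$ are constant. The remaining terms show that $d=0$ and that $\varphi/t$ is constant.
- For III and V, the term linear in $y'$ shows that $t\varphi'/\varphi$ is constant. For III, the remaining terms show that $tc/\varphi$ and $t/(c\varphi)$ are constant. For V, the $\delta$-term gives $\varphi'^2=1$.

In every case $\phi$ is a scaling. If $\varphi=t$, the same comparison gives $c=\pm1$. ∎

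**Proposition 4.4.** *If the equations are not of Picard type, then $(t_1,y_1)$ and $(t_2,y_2)$ are classically related.*

*Proof.* Suppose $\pi_1(M_1)\ne1$. By Proposition 3.1, after a Bäcklund transformation the first equation is the target of a folding of degree $d>1$. Lift $y_1$ locally to a transcendent of the source. By Lemma 4.2, the fundamental group for the source has order $|\pi_1(M_1)|/d$.

The source is not of Picard type. Indeed, multiplication by $n$ on the elliptic curve is a self-map of Picard's equation of degree $n^2$. So in that case $\pi_1(M)$ is infinite, by Lemma 4.2.

Repeating this for both equations, we may assume that $M_1$ and $M_2$ are simply connected. Then $d_1=d_2=1$ by Lemma 4.2, and Lemma 4.3 applies. ∎

## 5. The first two variational equations

Fix a transcendent and put $K=K^{(0)}=\mathbb C(t,y,y')$. The field $K^{(1)}$ is the Picard–Vessiot extension of $K$ for the linearised equation.

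**Proposition 5.1.** *The Galois group of $K^{(1)}/K$ is $SL_2(\mathbb C)$.*

*Proof.* Otherwise its identity component is solvable. Then some nonzero solution $\xi$ of the linearised equation has $r=\xi'/\xi\in K^{alg}$. This property is preserved by the changes of variables below. We show that it is impossible.

**Types I–V.** Boutroux's scaling [Bo] and its analogues put the equation in the form

$$u''+\frac{u'}x=F(u,x)=F_0(u)+\frac{F_1(u)}x+\frac{F_2(u)}{x^2}.$$

Primes now denote $d/dx$. The $F_j$ are rational in $u$ for I, II, IV, and rational in $e^u$ for III, V. We do not need $F_2$ explicitly.

| type | $y$ | $x$ | $F_0$ | $F_1$ |
|---|---|---|---|---|
| I | $t^{1/2}u$ | $\frac45t^{5/4}$ | $6u^2+1$ | $0$ |
| II | $t^{1/2}u$ | $\frac23t^{3/2}$ | $2u^3+u$ | $\frac23\alpha$ |
| III, $D_6$ | $e^u$ | $t$ | $\gamma e^{2u}+\delta e^{-2u}$ | $\alpha e^u+\beta e^{-u}$ |
| III, $D_7$ | $t^{1/3}e^u$ | $\frac32t^{2/3}$ | $\alpha e^u+\delta e^{-2u}$ | $\frac32\beta e^{-u}$ |
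| III, $D_8$ | $e^u$ | $2t^{1/2}$ | $\alpha e^u+\beta e^{-u}$ | $0$ |
| IV | $tu^2$ | $\frac12t^2$ | $\frac34u^5+2u^3+u$ | $-\frac12\alpha u$ |
| V | $\coth^2\frac u2$ | $t$ | $-\frac\delta4\sinh2u$ | $-\frac\gamma2\sinh u$ |

In each case $F_1\,du$ has a primitive rational in $u$, respectively $e^u$.

Put $p=u'$ and $h=\frac12p^2-\int F_0\,du$. Let $z=u$ for I and II, $z=e^u$ for III and V, and $z=u^2$ for IV. On a level curve of $h$ we have $du/p=dz/\sqrt{G}$, where, in the order of the table, $G$ is

$$4z^3+2z+2h,\quad z^4+z^2+2h,\quad \gamma z^4+2hz^2-\delta,\quad 2\alpha z^3+2hz^2-\delta,$$
$$2\alpha z^3+2hz^2-2\beta z,\quad z^2(z+2)^2+8hz,\quad 2hz^2-\tfrac\delta8(z^4+1).$$

Each of these families of genus one curves has a nodal member, and so has nonconstant $j$-invariant. Its monodromy has finite index in $SL_2(\mathbb Z)$. Hence:

$(*)$ *The periods of $du/p$ are not all Liouvillian functions of $h$.*

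We have $r'+r^2+r/x=F_u$ and $p''+p'/x=F_up+F_x+p/x^2$. So $\sigma=pp'-p^2r$ satisfies

$$\sigma'+\frac\sigma x=\frac{\sigma^2}{p^2}+\frac{g}{x^2}-\frac{2pF_2}{x^3},\qquad g=p^2-pF_1.\tag{2}$$

In the coordinates $(u,h,x)$ the derivation is

$$p\,\partial_u+\Big(-\frac gx+\frac{pF_2}{x^2}\Big)\partial_h+\partial_x.$$

Expand $\sigma=\sum_{\mu\ge\nu}\sigma_\mu x^{-\mu}$ as a Puiseux series with coefficients in $\mathbb C(z,h)^{alg}$ and $\sigma_\nu\ne0$. The kernel of $p\,\partial_u$ on this coefficient field is $\mathbb C(h)^{alg}$.

Put $I(h)=\oint p\,du$, for a cycle on the level curve. Then

$$I_h=\oint \frac{du}p,\qquad I_{hh}=-\oint \frac{du}{p^3}.$$

We will multiply coefficient identities from (2) by $du/p$ and integrate. This is legitimate because a multiple of any cycle lifts to the finite cover on which the relevant coefficients are defined.

- If $\nu<0$, the leading term of $\sigma^2/p^2$ cannot cancel.
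- If $\nu=0$, then $p\,\partial_u(-1/\sigma_0)=p^{-2}$. So $I_{hh}=0$ for all cycles, contradicting $(*)$.
- If $0<\nu<1$, the coefficients of $x^{-\nu}$ and $x^{-2\nu}$ give $\partial_u\sigma_\nu=0$ and $p\,\partial_u\sigma_{2\nu}=\sigma_\nu^2/p^2$. Again $I_{hh}=0$.

So $\nu\ge1$. Then $f=\sigma_1$, which may be zero, lies in $\mathbb C(h)^{alg}$. The coefficient of $x^{-2}$ gives

$$p\,\partial_u\sigma_2=\frac{f^2}{p^2}+(1+f_h)\,g.$$

Since $\oint F_1\,du=0$, integration yields

$$f^2I_{hh}=(1+f_h)\,I.$$

If $f=0$, all the $I$ vanish. If $f\ne0$, this linear equation has the solution $\exp(-\int dh/f)$, so all its solutions are Liouvillian. Both conclusions contradict $(*)$.

**Type VI.** Put $G=y(y-1)(y-t)$ and $u=\int_\infty^ydy/\sqrt G$. Fuchs's form of the equation (see [Ma]) is

$$u''+au'+bu=F,\qquad a=\frac{2t-1}{t(t-1)},\quad b=\frac1{4t(t-1)},$$

with $F\in\mathbb C(t,y,\sqrt G)$. Writing $\partial_u=\sqrt G\,\partial_y$, we obtain

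$$r'+r^2+ar+b=\partial_uF.\tag{3}$$

Put $p=y'/\sqrt G$. In the coordinates $(t,y,p)$ the derivation is $p\,\partial_u+\partial_t+(a_1p+a_0)\partial_p$, with $a_0,a_1$ independent of $p$. Only the first term raises the degree in $p$.

Expand $r=\sum_{\mu\le\nu}r_\mu p^\mu$ over $\mathbb C(t,y)^{alg}$, with leading exponent $\nu$. The holomorphic form $dy/\sqrt G$ is not exact on any finite cover. So no nonzero element of $\mathbb C(t)^{alg}$ lies in the image of $\partial_u$.

- If $\nu>1$, the leading term of $r^2$ in (3) cannot cancel.
- If $\nu=1$, then $\partial_u(1/r_1)=1$, which is impossible.
- If $0<\nu<1$, then $\partial_ur_\nu=0$ and $\partial_ur_{2\nu-1}=-r_\nu^2$, which is impossible.

So $r$ has no positive powers of $p$. Then $r_0\in\mathbb C(t)^{alg}$ and

$$r_0'+r_0^2+ar_0+b=\partial_u(F-r_{-1}).$$

The left side must vanish. This is impossible, since Legendre's equation $u''+au'+bu=0$ has Galois group $SL_2(\mathbb C)$. ∎

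Write $\mathrm{Sym}^d$ for the space of binary forms of degree $d$.

**Proposition 5.2.** *For a non-Picard equation, $K^{(2)}$ has transcendence degree $9$ over $\mathbb C(t)$.*

*Proof.* The 2-jets of area-preserving germs of $(\mathbb C^2,0)$ form the 7-dimensional group $SL_2\ltimes\mathrm{Sym}^3$. The 2-jet of $\Phi(t;\varepsilon)-\Phi(t;0)$ is a point of this group whose logarithmic derivative is defined over $K$. So $K^{(2)}/K$ is a Picard–Vessiot extension. Its Galois group $H$ is a subgroup acting by substitution in $\varepsilon$. We must show that $H$ is the whole group.

By Proposition 5.1, $H$ surjects onto $SL_2$. Since $\mathrm{Sym}^3$ is irreducible, a proper such subgroup is a Levi subgroup. Suppose this is the case. After an area-preserving change of $\varepsilon$, the group $H$ acts linearly.

Use $\Phi(t;\cdot)$ to transport the standard flat connection of the $\varepsilon$-plane. Its Christoffel symbols at $\Phi(t;0)$ lie in $K^{(2)}$ and are $H$-invariant. So they lie in $K=\mathbb C(X)$. They define a rational torsion-free connection $\nabla$ on the fibres of $X$ that preserves $\omega$.

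Invariance of $\nabla$ under the flow is a system of equations in the Christoffel symbols and their $v$-derivatives. It holds along our solution, which is Zariski dense. So it holds identically.

The polar divisor of $\nabla$ is therefore invariant, and $\nabla$ is regular on $X^\circ$ by Lemma 2.2. Its curvature is $\omega$ times a trace-free endomorphism, which is defined over $K$ and invariant under the flow. By Proposition 5.1 and Schur's lemma, the curvature vanishes.

The universal cover of $M$ thus has a basis of parallel 1-forms. They are closed because $\nabla$ is torsion-free, and hence exact. Their wedge product is a nonzero constant multiple of $\omega$. So $\omega$ is exact on the universal cover. This cover is finite by Proposition 3.1, so $[\omega]=0$ in $H^2(M,\mathbb C)$. This contradicts Lemma 2.1. ∎

## 6. Proof of Theorems A and C

Let $\mathfrak h$ be the Lie algebra of divergence-free formal vector fields in $\varepsilon=(\varepsilon_1,\varepsilon_2)$. Taking Hamiltonians identifies it with $\prod_{d\ge1}\mathrm{Sym}^d$.

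**Lemma 6.1.**

1. *$\mathfrak h$ is simple, and every automorphism preserves the subalgebra of fields vanishing at $0$.*
2. *A subalgebra that is closed in the formal topology and surjects onto $\mathrm{Sym}^1\oplus \mathrm{Sym}^2\oplus \mathrm{Sym}^3$ equals $\mathfrak h$.*

*Proof.* (1) If $\xi(0)\ne0$, then $\xi=\partial/\partial\varepsilon_1$ in suitable formal area-preserving coordinates. So $\operatorname{ad}\xi$ is surjective. Every nonzero ideal contains such a $\xi$, as one sees by bracketing with constant fields. Hence $\mathfrak h$ is simple.

If $\xi(0)=0$, then $\operatorname{ad}\xi$ acts on the finite-dimensional quotient $\mathrm{Sym}^1\oplus\mathrm{Sym}^2$. It is singular on the subspace $\mathrm{Sym}^2=\mathfrak{sl}_2$, so it is not surjective. Thus vanishing at $0$ is an intrinsic property of $\xi$.

(2) The bracket $[\mathrm{Sym}^3,\mathrm{Sym}^d]$ is a nonzero $SL_2$-submodule of $\mathrm{Sym}^{d+1}$, so it equals $\mathrm{Sym}^{d+1}$. Hence the associated graded of the subalgebra is everything. Closedness finishes the proof. ∎

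### The Lie algebra of a tuple of transcendents

Shrink $U$ around a general point. Let $\mathcal M$ be its field of meromorphic functions, with coordinate derivations $\partial_j$. Regard $\Phi_i=\Phi_i(t_i;\varepsilon)$ as an element of $\mathcal M[[\varepsilon]]^2$.

Let $\Delta$ be any $\mathbb C$-linear derivation of the abstract field $\mathcal M$, acting on series coefficientwise. There is a unique formal vector field $\Theta_i(\Delta)$ in $\varepsilon$, with coefficients in $\mathcal M$, such that

$$\Delta\Phi_i=\Delta(t_i)\,V_i(t_i,\Phi_i)+\Theta_i(\Delta)\,\Phi_i.\tag{4}$$

It is divergence-free, because $V_i$ is and $\det(\partial\Phi_i/\partial\varepsilon)=1$. Put $\Theta=(\Theta_1,\dots,\Theta_n)$. Each coordinate of $\Theta$ is a Kähler differential of $\mathcal M/\mathbb C$. The differential equations say that $\Theta(\partial_j)=0$.

The operator $\Delta-\Theta_i(\Delta)$ is the unique continuous derivation of $\mathcal M[[\varepsilon]]$ that extends $\Delta$ and acts on rational functions of $(t_i,\Phi_i)$ as $\Delta(t_i)v_i$. This characterisation is compatible with brackets. Therefore

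$$\Theta([\Delta_1,\Delta_2])=\Delta_1\Theta(\Delta_2)-\Delta_2\Theta(\Delta_1)-[\Theta(\Delta_1),\Theta(\Delta_2)].\tag{5}$$

Let $\mathcal I$ be the space of finite $\mathcal M$-linear relations among the coordinates of $\Theta$. Derivations form the full dual of the space of Kähler differentials. So the image of $\Theta$ is exactly the annihilator of $\mathcal I$.

By (5), $\partial_j\Theta(\Delta)=\Theta([\partial_j,\Delta])$. It follows that $\mathcal I$ is stable under applying $\partial_j$ to coefficients. Take a reduced echelon basis of the relations among any finite set of coordinates. The derivative of a basis vector is a relation vanishing in every pivot position, so it is zero. Hence **$\mathcal I$ is spanned by relations with coefficients in $\mathbb C$.**

Let $\mathfrak g\subset\mathfrak h^n$ be the closed subspace defined by these constant relations. Every element of $\mathfrak g$ is a value of $\Theta$. By (5), $\mathfrak g$ is a Lie subalgebra.

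### Proof of Theorem C

Take $n=1$. By (4), $dt$ and the Taylor coefficients of $\Theta$ of order at most $m$ span the same space as the differentials of the elements of $K^{(m)}$. Moreover $dt$ is not in the span of those coefficients, since $\Theta(\partial_j)=0$ and $t$ is nonconstant.

So $\operatorname{trdeg}K^{(m)}/\mathbb C(t)$ is the dimension of the image of $\mathfrak g$ in $\bigoplus_{d=1}^{m+1}\mathrm{Sym}^d$. For $m=2$ this image is everything, by Proposition 5.2. By Lemma 6.1, $\mathfrak g=\mathfrak h$. The transcendence degree is therefore $\sum_{d=1}^{m+1}(d+1)=(m+1)(m+4)/2$. ∎

### Proof of Theorem A

By the case $n=1$, no nonzero relation in $\mathcal I$ involves only one index $i$. So $\mathfrak g$ surjects onto each factor of $\mathfrak h^n$. We claim that it surjects onto each pair of factors.

Suppose this fails for the pair $(1,2)$. By simplicity and Goursat's lemma, the image is the graph of an automorphism of $\mathfrak h$. By Lemma 6.1, there is then a constant invertible matrix $c$ such that

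$$\Theta_2|_{\varepsilon=0}=c\,\Theta_1|_{\varepsilon=0}.$$

By (4), $\Theta_i(\Delta)$ vanishes at $\varepsilon=0$ exactly when $\Delta|_{K_i}=\Delta(t_i)v_i$. So every derivation that vanishes on $K_1$ restricts on $K_2$ to a multiple of $v_2$.

Let $N\subset X_1\times X_2$ be the subvariety with function field $K_1K_2$. Suppose the general fibres of $N\to X_1$ have positive dimension. Then they are algebraic curves tangent to $v_2$, and they cover a dense subset of $X_2$. A one-parameter subfamily sweeps out an invariant surface meeting $X_2^\circ$, contrary to Lemma 2.2.

Hence $K_1^{alg}=K_2^{alg}$. By Proposition 4.4 the two pairs are classically related, contrary to the hypothesis. This proves the claim.

We now use Ribet's argument. For each $j\ne i$, the kernel of the $j$-th projection is an ideal of $\mathfrak g$ that surjects onto the $i$-th factor. The iterated bracket of these ideals lies in the $i$-th factor. It equals that factor because $[\mathfrak h,\mathfrak h]=\mathfrak h$. Thus $\mathfrak g=\mathfrak h^n$ and $\mathcal I=0$.

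In particular, the $2n$ components of $\Theta|_{\varepsilon=0}$ are linearly independent. They are $\mathcal M$-linear combinations of differentials of elements of $K_1\cdots K_n$, and they vanish on every $\partial_j$. The restrictions of the $\partial_j$ to this field span a space of dimension $\operatorname{rank}(\partial_jt_i)$. Hence

$$\operatorname{trdeg}_{\mathbb C}K_1\cdots K_n\ge2n+\operatorname{rank}(\partial_jt_i).\qquad∎$$

## 7. Proof of Theorem B

Part 1 is Theorem A with all $t_i=t$. The converse direction is clear, since classical transformations are algebraic.

For part 2, put $k=\mathbb C(t)^{alg}$. By Lemma 4.3, $A$ is the group of all automorphisms of the differential field $kK$ over $k$, and it acts on the geometric generic fibre of $S$.

**Lemma 7.1.** *$A$ acts freely on the components of $Y$ of multiplicity one. In particular $|A|\le4$.*

*Proof.* Let $g\in A$. It preserves $v$, $\omega$ and $\chi$.

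First, $g$ has finite order. Some power of $g$ fixes every $D_i$ and acts trivially on the definite lattice $Q/\mathbb ZY$. Since $\chi(Y)\ne0$, this power acts trivially on $Q$, and hence on $Y^\perp$. An isometry trivial on $Y^\perp$ moves a class $e$ with $e\cdot Y=1$ by a multiple of $Y$. That multiple is zero because $e^2$ is preserved. So this power is trivial on the Picard group. By the proof of Lemma 4.3 it is $y\mapsto\pm y$.

Now suppose $g$ fixes a component of multiplicity one. That component has a unique neighbour in $D$, of multiplicity two, so $g$ fixes their common point. Let $x_1,x_2$ be local equations of the two curves, and let $\lambda_1,\lambda_2$ be the corresponding eigenvalues of $dg$.

The form $\omega$ is a unit times $dx_1\wedge dx_2/(x_1x_2^2)$, so its invariance gives $\lambda_2=1$. By (1), invariance of the polar part of $v$ gives $\lambda_1\lambda_2=1$. Thus $dg$ is the identity at a fixed point. As $g$ has finite order, $g=1$.

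Finally, an affine diagram of type $D$ or $E$ has at most four vertices of multiplicity one. ∎

Let $y_1,y_2$ be transcendents of the same equation with $K_1^{alg}=K_2^{alg}$. It remains to show that they lie in the same $A$-orbit.

Lift both along the same chain of transformations, as in Proposition 4.4. This gives transcendents $\tilde y_1,\tilde y_2$, in the same variable, of one equation whose surface $M$ is simply connected. By Lemma 4.2 they generate the same differential field $\tilde K$ over $k$.

So some element $g$ of the group $\tilde A$ of differential automorphisms of $\tilde K/k$ sends $\tilde y_1$ to $\tilde y_2$. It therefore sends $y_1$ to $y_2$.

By Lemma 4.2, the extension $\tilde K/kK_1$ corresponds to the universal cover of $M_1$. So it is Galois, and its Galois group lies in $\tilde A$. By Lemma 7.1, $\tilde A$ has order at most 4 and is abelian. Hence $g$ preserves $kK_1$. It restricts to an element of $A$ sending $y_1$ to $y_2$. ∎
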